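\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\shE}{\mathcal{E}}
\newcommand{\shL}{\mathcal{L}}
\newcommand{\shM}{\mathcal{M}}
\newcommand{\shT}{\mathcal{T}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\maxid}{\mathfrak{m}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ra}{\rightarrow}

\begin{document}

\title{Curves with only $e$-fold ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
I determine the pairs $(p,e)$ for which every curve in characteristic $p$
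is a branched covering of $\PP^1$ with all ramification indices equal to $e$.
The only exceptions are $e\equiv\pm1$ modulo $p^2$ for odd primes $p$, and
$e\equiv\pm1$ modulo $8$ for $p=2$, where supersingular elliptic curves are
counterexamples. In characteristic zero, every curve of genus $g\geq2$ has a
covering with only triple ramification in each degree $d>5g$.
\end{abstract}

\maketitle

\section*{Introduction}

Fix an algebraically closed field $k$ of characteristic $p\geq0$ and an
integer $e\geq2$, and let $C$ be a smooth proper connected curve of genus $g$.
We say that a finite generically \'etale map $C\ra\PP^1$ has \emph{only
$e$-fold ramification} if each of its ramification points has index exactly
$e$. For $e=2$ and $p\neq2$ such maps exist by Fulton \cite{Fulton}. This paper
deals with the general question: \emph{For which $p$ and $e$ does every curve
have a map with only $e$-fold ramification?}

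Earlier work concerns $e=3$. Fried, Klassen, and Kopeliovich \cite{FKK} treated
general complex elliptic curves. Schr\"oer \cite{Schroeer} proved for $p\neq3$
that the curves in question have at least $\max(2g-3,g)$ moduli. Magaard and
V\"olklein \cite{MV} reached the generic curve for $p=0$, and Bouw and Wewers
\cite{BW} did so for all $p\neq3$. For a general complex curve of genus
$g\geq3$ the least degree is $2g+1$, and the maps of this degree are counted in
\cite{FMNP}. On arbitrary curves, maps with odd ramification indices were
constructed by Artebani and Pirola \cite{AP} for $p=0$, and by Sugiyama and
Yasuda \cite{SY} for $p=2$. Kedlaya, Litt, and Witaszek posed the problem of
triple ramification on arbitrary curves again in \cite{KLW}, Remark 5.5.

Our main result answers the question for all $p$ and $e$: \emph{Every curve over
$k$ has a map with only $e$-fold ramification, except if $p$ is odd and
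$e\equiv\pm1$ modulo $p^2$, or $p=2$ and $e\equiv\pm1$ modulo $8$. In these
cases no supersingular elliptic curve has one.} So Schr\"oer's locus is the
whole moduli space, for $e=3$ and for every other nonexceptional index. More
precisely, Theorem \ref{main} identifies the only obstruction on a given curve.
If $p>0$ does not divide $e$, and $p^N$ is maximal with $e\equiv\pm1$ modulo
$p^N$, then the map exists if and only if $C$ has a pseudo-coordinate of level
$N$ in the sense of Hoshi \cite{Hoshi}.

The method also controls degrees. For $p=0$, $g\geq2$, and every $d>5g$, we
obtain on every curve a map of degree $d$ with only triple ramification and at
most one ramification point in each fiber (Theorem \ref{degree}). Its monodromy
group is $A_d$. Artebani and Pirola \cite{AP} realized this group on every
curve for $d\geq12g+4$. Two questions are left open. I do not know how far
$5g+1$ can be lowered towards the generic value $2g+1$, nor whether the
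obstruction ever occurs in genus $g\geq2$.

The idea of the proof is to start with a convenient function and to break up
its ramification points locally into $e$-fold points. Doing so moves the curve
in moduli. We move it back by inserting small copies of $z\mapsto z^e$ at
general points, which act like Schiffer variations. Such insertions were used
on generic curves in \cite{BW}, and killing obstructions by attaching rational
curves is familiar from Graber, Harris, and Starr \cite{GHS}. For $p>0$ we also
modify functions by adding Frobenius powers, a device taken from \cite{SY}.

The paper is organized as follows. Section 1 introduces the obstruction and
computes it for elliptic curves. Section 2 provides local deformations, and
Section 3 realizes them on a fixed curve. In Section 4 we show that many
ramification points, wild ones included, break up into $e$-fold points. The
main result is proved in Section 5, and the degree bound in Section 6.

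\section{Pseudo-coordinates}

Curves are smooth, proper, and connected. By a \emph{function} on $C$ we mean
an element $f\in k(C)$ with $df\neq0$, that is, a finite generically \'etale
map to $\PP^1$. A \emph{germ} is a series $\varphi\in k((z))$ with
$d\varphi\neq0$. Its \emph{index} is the pole order if $\varphi$ has a pole,
and the order of $\varphi-\varphi(0)$ otherwise. A function has a germ $f_x$ at
each closed point $x$, defined up to coordinate change. A germ of index $c$ not
divisible by $p$ has the form $M(u^c)$, with $M\in\PGL_2(k)$ and $u$ a
uniformizer.

Suppose $p>0$, and let $q>1$ be a power of $p$. The group $\GL_2(k((z^q)))$
acts on germs by fractional linear transformations, and
\begin{equation}\label{derivative}
\gamma(\varphi)'=\frac{\det\gamma}{(c\varphi+d)^2}\,\varphi'
\qquad\text{for}\qquad
\gamma(\varphi)=\frac{a\varphi+b}{c\varphi+d}.
\end{equation}
A germ is a \emph{pseudo-coordinate modulo $q$} if its orbit contains a
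uniformizer. A function is one if all its germs are. This notion comes from
\cite{SY} for $q=4$ and from \cite{Hoshi} in general. For the related dormant
opers of higher level, see \cite{Wak22}. In any characteristic, we regard every
germ as a pseudo-coordinate modulo $1$.

For $p\nmid e$, let $q(e)\geq1$ be the largest power of $p$ with
$e\equiv\pm1$ modulo $q(e)$. For $p=0$ we put $q(e)=1$. Note that $q(e)\geq4$
if $p=2$, and $q(e)\geq3$ if $p=3$. The identity
$u^{mq\pm1}=(u^m)^qu^{\pm1}$ gives:

\begin{proposition}\label{necessary}
If $p\nmid e$, then germs of index $1$ or $e$ are pseudo-coordinates modulo
$q(e)$. Hence so is every function with only $e$-fold ramification.
\end{proposition}

For small moduli this puts no restriction on the curve, by known results:

\begin{proposition}\label{low level}
Every curve has a pseudo-coordinate modulo $p$ if $p$ is odd, and modulo $4$ if
$p=2$. Ordinary elliptic curves have pseudo-coordinates modulo every power $q$
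of $p$.
\end{proposition}

\proof
On an ordinary elliptic curve choose a divisor $D$ whose class has order
$q>1$, and write $qD=\operatorname{div}(f)$. Then $f$ is not a $p$-th power, so
$df/f$ is a nonzero regular form, and therefore has no zeros. Locally
$f=z^{mq}v$ for a unit $v$, and $v-v(0)$ is a uniformizer.

For $p=2$, every curve has a tame function by \cite{SY}, and its indices are
$\equiv\pm1$ modulo $4$. Now let $p$ be odd. The case $g=0$ is trivial. On a
supersingular elliptic curve the invariant differential is exact, say $df$, and
each $f_x$ is the sum of a uniformizer and a $p$-th power.

For $g\geq2$ we use Mochizuki's theorem that $C$ carries a dormant indigenous
bundle (\cite{Mochizuki}, Chapter II, Theorem 2.8; see also \cite{Wak14},
Theorem 3.3). This is a $\PP^1$-bundle with a connection of $p$-curvature zero
and a section everywhere transverse to the connection. By Cartier descent, the
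bundle and its connection come from a $\PP^1$-bundle on the curve with function
field $k(C)^p$. A rational trivialization of the latter turns the section into
a function $f$. A trivialization near $x$ turns it into an unramified germ. The
two trivializations differ by an element of $\PGL_2(k(C)^p)$.
\qed

\medskip
The next level is obstructed. The passage to vector bundles in the following
proof goes back to \cite{Hoshi}.

\begin{proposition}\label{supersingular}
Let $q=p^2$ if $p$ is odd, and $q=8$ if $p=2$. A supersingular elliptic curve
$C$ has no pseudo-coordinate modulo $q$.
\end{proposition}

\proof
Suppose $f$ is one. Write $f_x=\gamma_x(u_x)$ with uniformizers $u_x$, and with
$\gamma_x$ constant for almost all $x$. For $r\mid q$, let $C_r$ be the
supersingular curve with function field $k(C)^r$. The lattices
$\gamma_x\cdot k[[z^q]]^{\oplus2}$ define a vector bundle of rank two on $C_q$.
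Let $\shE_r$ be its pullback to $C_r$. The vector $(f,1)$ spans a line
subbundle $\shL\subset\shE_1$, generated at $x$ by $\gamma_x\cdot(u_x,1)$. The
canonical connection sends this generator to $\gamma_x\cdot(1,0)\,du_x$, and so
induces an isomorphism
\begin{equation}\label{oper}
\shL\longrightarrow(\shE_1/\shL)\otimes\Omega^1_C.
\end{equation}
Thus $\shE_1$ is an extension of $\shL$ by itself. In particular, all $\shE_r$
are semistable.

The degree of $\shE_{p^2}$ is even. Indeed, $p^2\deg\shE_{p^2}=2\deg\shL$ if
$p$ is odd, and $\deg\shE_4=2\deg\shE_8$ if $p=2$. By Atiyah's classification
\cite{Atiyah}, the bundle $\shE_{p^2}$ is a sum of two line bundles of equal
degree, or an extension of a line bundle by itself. Frobenius annihilates
$H^1(\O)$ on a supersingular curve, so in both cases
$\shE_p=\shM\oplus\shM'$ with summands of equal degree. Both pull back to
$\shL$, by Jordan--H\"older. Their difference is therefore $p$-torsion, whence
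$\shM\simeq\shM'$. Now the inclusion $\shL\subset\shE_1=\shL\oplus\shL$ is
given by a constant vector, so it is pulled back from $C_p$. This forces
(\ref{oper}) to vanish, a contradiction.
\qed

\section{Deformations of germs}

In Sections 2--4 we assume $p\nmid e$ and write $q=q(e)$. So $q=1$ or $q\geq3$.
In the latter case $1,\varphi,\varphi^2$ are linearly independent over
$k((z^q))$ for every germ $\varphi$, because $\varphi$ generates the extension
$k((z^q))\subset k((z))$.

A \emph{deformation} of a germ $\varphi$ is an element $G$ of the localization
$k[[z,t]]_{(t)}\subset k((z))[[t]]$ that has the form
$$
G=\gamma(\varphi),\qquad \gamma\in\GL_2\bigl(k((z^q))[[t]]\bigr),\qquad
\gamma\equiv1 \bmod t.
$$
For $q=1$ this only says $G\equiv\varphi$ modulo $t$. For $q\geq3$ it suffices
that $G\equiv\varphi$ modulo $t$ and $G=\gamma(\varphi)$ with $\gamma$
invertible over $k((z^q))((t))$. Indeed, scale $\gamma$ to be integral and
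nonzero modulo $t$; its reduction is then a scalar by the linear independence
above.

Let $K$ be an algebraic closure of $k((t))$. For each $\xi\in K$ of positive
valuation, including $\xi=0$, we expand $G$ in $K((z-\xi))$. The resulting
germs over $K$ are the \emph{generic germs} of $G$. Only finitely many are
ramified: if $G=a/b$, then $a'b-ab'$ has finitely many zeros by Weierstrass
preparation.

Call $\beta\in k(z)$ \emph{elementary} if it is a composition of elements of
$\PGL_2(k)$ and copies of $z\mapsto z^e$. Its indices are then powers of $e$,
and for $q\geq3$ it lies in the $\GL_2(k(z^q))$-orbit of $z$. Together with the
criterion above, this shows:

\begin{lemma}\label{scaling}
Let $\beta\in k(z)$ have leading term $z^c$ at infinity, with $c\geq1$ and
$p\nmid c$. Suppose that $\beta$ is elementary or that $q=1$. Then
$t^c\beta(z/t)$ is a deformation of $z^c$. Its index at $\xi$ is the index of
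$\beta$ at $\xi/t$.
\end{lemma}

We need two supplies of elementary functions.

\begin{lemma}\label{poles}
For each $j\geq0$ there are elementary functions as follows:
\begin{enumerate}
\item[(i)] A monic polynomial $P_j$ of degree $e^j$ whose finite ramification
points have index $e$.
\item[(ii)] A function $\beta_j$ with leading term $z$ at infinity and a pole
of order $e^j$ at $0$, whose other ramification points have index $e$.
\end{enumerate}
\end{lemma}

\proof
Put $P_0=z$ and $P_{j+1}=(P_j-a)^e$, where $a$ is not a branch point of $P_j$.
For general $a,b\in k$, the function $((P_j+a)/(P_j+b))^e$ has index $e^j$ at
infinity and index $1$ or $e$ elsewhere. It takes the value $1$ at infinity,
and also at the unramified points where $P_j+a=\zeta(P_j+b)$ with $\zeta^e=1$,
$\zeta\neq1$. Changing coordinates on source and target gives $\beta_j$.
\qed

\medskip
Define a set of exponents by $E=\{1\}$ if $q=1$, by $E=\{q-2\}$ if $q\geq3$ is
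odd, and by $E=\{q-2,q-1\}$ if $p=2$.

\begin{lemma}\label{bubbles}
For each $\nu\in E$ there is an elementary function $\beta$ with only $e$-fold
ramification whose expansion at infinity is $z+cz^{-\nu}+O(z^{-\nu-1})$ with
$c\neq0$.
\end{lemma}

\proof
It suffices to find such a function $\rho(u)$ with $\rho-u$ of order $\nu+2$ at
$u=0$, and to set $\beta(z)=1/\rho(1/z)$. If $q=1$, then $p\neq2,3$, and with
$\rho_0=((1+u)^e-1)/e$ we take
$$
\rho=\frac{\rho_0}{1+\frac{e-1}{2}\rho_0}=u-\frac{e^2-1}{12}u^3+O(u^4).
$$
If $q\geq3$, write $\pm e=1+mq$. Then $p\nmid m$, and
$$
\rho=(1+u)^{1+mq}-1=u+mu^q+mu^{q+1}+O(u^{q+2})
$$
settles the case $\nu=q-2$. Finally let $p=2$. Choose $\zeta\neq1$ with
$\zeta^{q-1}=1$, and put $\mu=\zeta u/(1+au)$. Since $\mu'=\zeta+O(u^2)$, we
have
$$
\tilde\rho=\mu^{-1}\circ\rho\circ\mu=u+u^q+\zeta u^{q+1}+O(u^{q+2}).
$$
Hence $\tilde\rho\circ\rho=u+(1+\zeta)u^{q+1}+O(u^{q+2})$. For general
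$a\in k$, the ramification points of $\tilde\rho$ avoid the branch points of
$\rho$, so the composition has only $e$-fold ramification.
\qed

\section{Gluing deformations on a fixed curve}

Let $f$ be a pseudo-coordinate modulo $q$ on $C$, and $\partial=d/df$. Let
$S\subset C$ be a finite set containing the poles and the ramification points
of $f$, and $U=C-S$. At each $x\in S$ choose a uniformizer $z$, lying in the
orbit of $f_x$ if $q>1$.

Consider the sheaf $\shT$ of regular vector fields contained in the
$k(C)^q$-span of $\partial,f\partial,f^2\partial$. It is a vector bundle on the
curve $C_q$ with function field $k(C)^q$. For $q=1$ it is the tangent sheaf.
These three fields generate $\shT(U)$ over the ring $\O(U)^q$ of $q$-th powers.
By (\ref{derivative}), their span $V_x$ over $k((z^q))$ is also spanned by
$\partial_z,z\partial_z,z^2\partial_z$, and the latter generate the completed
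stalk $\shT_x^\wedge$ over $k[[z^q]]$. As $U$ is affine,
\begin{equation}\label{cech}
H^1(\shT)=\Bigl(\bigoplus_{x\in S}V_x\Bigr)\Big/
\Bigl(\shT(U)+\bigoplus_{x\in S}\shT_x^\wedge\Bigr).
\end{equation}

Let $B$ be a local Artin $k$-algebra with residue field $k$, and $R$ one of the
rings $\O(U)$, $k[[z]]$, $k((z))$. A \emph{lift} of $\varphi\in R$ is an element
$\gamma(\varphi)\in R\otimes B$, where $\gamma\in\GL_2(R^q\otimes B)$ is the
identity modulo $\maxid_B$. Suppose we are given lifts $G_x$ of
$f_x\in k((z))$ for all $x\in S$. A \emph{gluing} of the $G_x$ consists of a
lift $F$ of $f\in\O(U)$ and lifts $\sigma_x$ of $z\in k[[z]]$ with
$F=G_x\circ\sigma_x$ for all $x\in S$.

\begin{lemma}\label{obstruction}
Let $I\subset\maxid_B$ be an ideal with $\maxid_BI=0$. A gluing over $B/I$
determines a class in $H^1(\shT)\otimes I$, and it extends to $B$ if this class
vanishes. Replacing the $G_x$ by lifts $G_x+v_x$ with $v_x\in k((z))\otimes I$
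changes the class by $(v_x\partial)_x$.
\end{lemma}

\proof
Multiplying $\gamma$ by
$1+\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, with entries
$a,b,c,d\in R^q\otimes I$, changes the lift $\gamma(\varphi)$ by
\begin{equation}\label{first order}
b+(a-d)\varphi-c\varphi^2.
\end{equation}
Conversely, two lifts of $f_x$ that agree modulo $I$ differ by such a term.
This is clear for $q=1$. For $q\geq3$, linear independence of $1,f_x,f_x^2$
shows that the two matrices agree modulo $I$ up to a scalar.

Extend $F$ and $\sigma_x$ arbitrarily to lifts over $B$. Then
$G_x\circ\sigma_x$ is a lift of $f_x$. To see this for $q\geq3$, write
$f_x=\gamma_0(z)$, $G_x=\gamma(f_x)$, and $\sigma_x=\delta(z)$. Substituting
$\sigma_x$ preserves the ring $k((z^q))\otimes B$, and takes $\gamma\gamma_0$
to some matrix $\gamma_1\equiv\gamma_0$ modulo $\maxid_B$. We get
$G_x\circ\sigma_x=\gamma_1\delta\gamma_0^{-1}(f_x)$.

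Hence $(G_x\circ\sigma_x-F)\partial$ lies in $V_x\otimes I$, and these elements
define the class. By (\ref{first order}), changing the extensions of $F$ and
$\sigma_x$ alters them by arbitrary elements of $\shT(U)\otimes I$ and
$\shT_x^\wedge\otimes I$, respectively. Both assertions now follow from
(\ref{cech}).
\qed

\begin{lemma}\label{algebraization}
Let $G_x$, $x\in S$ be deformations of the $f_x$ that admit compatible gluings
modulo $t^n$ for all $n$. Then there is a function on $C_K$ that is unramified
at the points specializing into $U$, and whose germs at the points specializing
to $x\in S$ are the generic germs of $G_x$.
\end{lemma}

\proof
Put $A=k[[t]]$. In the limit, $\sigma_x$ defines an automorphism of $A[[z]]$.
So $G_x\circ\sigma_x$ lies in $k[[z,t]]_{(t)}$, and has the same generic germs
as $G_x$ up to coordinate change. Write it as a fraction whose denominator is a
distinguished polynomial. These denominators define a relative effective
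Cartier divisor $D\subset C_A$, and the $F$ form a compatible system of
sections of $\O(D)$ modulo $t^n$. By the theorem on formal functions
(\cite{EGA}, Theorem 4.1.5), they come from a section over $C_A$. This rational
function has expansion $G_x\circ\sigma_x$ at $x\in S$. At the points of $U$ it
is regular and \'etale, because its reduction $f$ is.
\qed

\medskip
At the cost of additional $e$-fold points, the obstructions can always be
removed:

\begin{proposition}\label{gluing}
Let $G_x$, $x\in S$ be arbitrary deformations of the $f_x$. Then there is a
function on $C_K$ each of whose germs has index $1$ or $e$, or is a generic
germ of some $G_x$.
\end{proposition}

\proof
For $y\in U$ use the uniformizer $z=f-f(y)$. We first claim that the classes of
$z^{-\nu}\partial\in V_y$ with $\nu\in E$ span $H^1(\shT)$, even if finitely
many $y$ are omitted. By Serre duality, a linear form on $H^1(\shT)$ is given
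by a homomorphism $\psi:\shT\ra\Omega^1_{C_q}$, followed by the sum of
residues. Write $\psi(f^i\partial)=\psi_i\,dw$, where $w=f^q$ is regarded as a
function on $C_q$, and $\psi_i\in\O(U)^q$. If $q=1$, the value of the form on
$z^{-1}\partial$ is $\psi_0(y)$. If $q\geq3$, its values on $z^{2-q}\partial$
and $z^{1-q}\partial$ are
$$
(\psi_2-2f\psi_1+f^2\psi_0)(y)\qquad\text{and}\qquad(\psi_1-f\psi_0)(y).
$$
Since $1,f,f^2$ are independent over $k(C)^q$, vanishing of the first
expression for almost all $y$ gives $\psi_0=\psi_2=2\psi_1=0$. For $p=2$,
vanishing of the second gives $\psi_1=0$. The claim follows.

So there are distinct points $y_1,\ldots,y_m\in U$ and exponents $\nu_i\in E$
such that the classes of $z^{-\nu_i}\partial\in V_{y_i}$ form a basis. Let
$b_i=z+c_iz^{-\nu_i}+\ldots$ be the functions from Lemma \ref{bubbles}, and $N$
a common multiple of the $\nu_i+1$. Over the ring
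$B=k[[t,\epsilon_1,\ldots,\epsilon_m]]$ with maximal ideal $\maxid$, put
$s_i=\epsilon_i^{N/(\nu_i+1)}$ and
$$
H_i=f(y_i)+s_ib_i(z/s_i)\equiv f+c_i\epsilon_i^Nz^{-\nu_i}
\mod\epsilon_i^{N+1}.
$$
By Lemma \ref{scaling}, this is a lift of $f_{y_i}$ over every Artin quotient
of $B$. Using (\ref{first order}), choose a matrix $\tau_i$ over $k((z^q))$
with $(1+\lambda\tau_i)(f)\equiv f+\lambda z^{-\nu_i}$ modulo $\lambda^2$. We
adjoin the $y_i$ to $S$ and set
$$
G_{y_i}=(1+\lambda_i\tau_i)(H_i),
$$
with $\lambda_i\in\maxid$ still to be determined.

Let $J=(t)+\maxid^{N+1}$. For $\lambda_i=-c_i\epsilon_i^N$, all our lifts are
trivial modulo $J$, so they glue over $B/J$. Suppose we have a gluing modulo
$\maxid^nJ$. By Lemma \ref{obstruction} and the choice of the $y_i$, it extends
modulo $\maxid^{n+1}J$ after changing the $\lambda_i$ by elements of
$\maxid^nJ$. In the limit we obtain compatible gluings over all Artin quotients
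of $B$, for certain series
$$
\lambda_i\equiv-c_i\epsilon_i^N \mod (t)+\maxid^{N+1}.
$$

The ring $B/(\lambda_1,\ldots,\lambda_m)$ has dimension at least one, and the
congruences show that it becomes Artinian modulo $t$. Normalizing a
one-dimensional integral quotient, we get a local homomorphism $B\ra k[[s]]$
that kills the $\lambda_i$ but not $t$. It makes $k((s))$ a finite extension of
$k((t))$, which we embed into $K$. Over $k[[s]]$ we have $G_{y_i}=H_i$, and the
generic germs of $H_i$ have index $1$ or $e$, whether or not $\epsilon_i$ maps
to zero. Now apply Lemma \ref{algebraization}.
\qed

\section{Splitting of ramification points}

We shall iterate Proposition \ref{gluing}, so we now consider germs over all
algebraically closed extensions of $k$ at once. A germ has \emph{depth} $0$ if
its index is $1$ or $e$. It has depth $\leq n+1$ if it is a pseudo-coordinate
modulo $q$ and has a deformation whose generic germs have depth $\leq n$.
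Constant deformations and induction show that depth $\leq n$ implies depth
$\leq n+1$. Germs of finite depth are called \emph{splittable}. These notions
are invariant under coordinate changes and under $\PGL_2(k)$. Since only
finitely many generic germs are ramified, a pseudo-coordinate is splittable as
soon as it has a deformation with splittable generic germs.

\begin{proposition}\label{local to global}
If $C$ has a function all of whose germs are splittable, then it has a function
with only $e$-fold ramification.
\end{proposition}

\proof
As long as the maximal depth is positive, Proposition \ref{gluing} lowers it
after extending the ground field. So the desired function exists over some
algebraically closed extension of $k$. Maps $C\ra\PP^1$ of a fixed degree are
parametrized by a $k$-scheme of finite type, and those with only $e$-fold
ramification form a constructible subset. Being nonempty, it contains a
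rational point.
\qed

\begin{lemma}\label{tame splitting}
The following germs are splittable:
\begin{enumerate}
\item[(i)] Germs of index $e^j$.
\item[(ii)] Germs of index $3$, provided $q=1$.
\item[(iii)] Germs of odd index, provided $p=0$.
\end{enumerate}
\end{lemma}

\proof
We use Lemma \ref{scaling}. For (i) take the polynomial $P_j$. For (ii) note
that $p\nmid 6e(e^2-1)$, and consider
$$
\rho=z^e\,\frac{(e-1)z-(e+1)}{(e+1)z-(e-1)},\qquad
\rho'=\frac{e(e^2-1)z^{e-1}(z-1)^2}{((e+1)z-(e-1))^2}.
$$
Its ramification points are $0,\infty,1$, with indices $e,e,3$. Change
coordinates so that the last one becomes a pole at infinity. Finally, for
$p=0$ the polynomial $(2a+1)\int(z^a-1)^2dz$ deforms a germ of index $2a+1$
into germs of index $1$ or $3$.
\qed

\medskip
In positive characteristic, the key fact is the following invariance.

\begin{proposition}\label{invariance}
Let $p>0$, and let $Q>e$ be a power of $p$. Then $\SL_2(k((z^Q)))$ preserves
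the set of splittable germs.
\end{proposition}

\proof
The group is generated by $\varphi\mapsto-1/\varphi$ and the translations. So
we must show that $\varphi+h^Q$ is splittable for splittable $\varphi$ and
$h\in k((z))$. We have $q\mid Q$ because $q\leq e+1$. Hence $\varphi+h^Q$ is a
pseudo-coordinate modulo $q$. Moreover, if $G$ deforms $\varphi$ and
$H\in k[[z,t]]_{(t)}$ reduces to $h$, then $G+H^Q$ deforms $\varphi+h^Q$.
Taking $H=h$ and using induction on the depth, we reduce to the case that
$\varphi$ has index $1$ or $e$. There are three cases.

First suppose that $h$ is regular. Then $\varphi+h^Q$ has the same index as
$\varphi$, since $Q>e$.

Next suppose that $h$ has a pole of order $m$, and that $\varphi$ is regular
and unramified. We may assume $\varphi=z$. Choose $j$ with $e^j>mQ$, and
consider the deformation $t\beta_j(z/t)+h^Q$, with $\beta_j$ from Lemma
\ref{poles}. Its generic germ at $\xi=0$ has a pole of order $e^j$, so it is
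splittable by Lemma \ref{tame splitting}. At $\xi\neq0$ the series $h$ is
regular, and the first case applies.

In general write $h=z^{-m}h_0$ with $h_0$ regular, and use the deformation
$\varphi+((z-t)^{-m}h_0)^Q$. At $\xi\neq t$ the first case applies. At $\xi=t$
the second case applies, because $\varphi$ and $\varphi'$ are units times
powers of $z$.
\qed

\medskip
On a proper curve, we can pass from $\SL_2$ to $\GL_2$:

\begin{corollary}\label{parity}
Let $p$ be odd, and $Q>e$ a power of $p$. Suppose $C$ has a function $f$ such
that each germ has the form $f_x=\gamma_x(u^{e^j})$, with
$\gamma_x\in\GL_2(k((z^Q)))$, a uniformizer $u$, and $j\geq0$ depending on $x$.
Then $C$ has a function with only $e$-fold ramification.
\end{corollary}

\proof
At the unramified points take $j=0$ and $\gamma_x$ constant. Write
$\ord(\det\gamma_x)=Qm_x$. We may assume that $\sum m_x$ is even. If $e$ is
odd, this is automatic, because $m_x\equiv\ord_x(df)$ modulo $2$ by
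(\ref{derivative}). If $e$ is even, choose $j\geq1$ with $e^j=1+mQ$. Then $m$
is odd, and rewriting $u=u^{-mQ}u^{e^j}$ at one unramified point changes the
parity of the sum.

Since $\Pic^0(C)$ is divisible, there is $h\in k(C)^\times$ with
$\ord_x(h)\equiv m_x$ modulo $2$ for all $x$. The germ of $h^Qf$ at $x$ arises
from $u^{e^j}$ by a matrix of determinant $h^Q\det\gamma_x$. This is a square
in $k((z^Q))$, so the matrix is a scalar multiple of an element of $\SL_2$.
Thus all germs of $h^Qf$ are splittable by Lemma \ref{tame splitting} and
Proposition \ref{invariance}, and Proposition \ref{local to global} applies.
\qed

\section{Curves with only $e$-fold ramification}

We can now state and prove the main result.

\begin{theorem}\label{main}
Let $C$ be a smooth proper connected curve over an algebraically closed field
of characteristic $p\geq0$, and let $e\geq2$.
\begin{enumerate}
\item[(i)] If $p=0$ or $p\mid e$, there is a finite generically \'etale map
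$C\ra\PP^1$ with only $e$-fold ramification.
\item[(ii)] If $p>0$ and $p\nmid e$, such a map exists if and only if $C$ has a
pseudo-coordinate modulo $q(e)$.
\end{enumerate}
\end{theorem}

Call $(p,e)$ \emph{exceptional} if $p$ is odd and $e\equiv\pm1$ modulo $p^2$,
or if $p=2$ and $e\equiv\pm1$ modulo $8$. Combining the theorem with
Propositions \ref{low level} and \ref{supersingular}, we get:

\begin{corollary}\label{all curves}
Every curve over $k$ has a map to $\PP^1$ with only $e$-fold ramification if
and only if $(p,e)$ is not exceptional. In particular, this holds for
$2\leq e\leq6$ in all characteristics.
\end{corollary}

\begin{corollary}\label{elliptic}
An elliptic curve has no map to $\PP^1$ with only $e$-fold ramification if and
only if it is supersingular and $(p,e)$ is exceptional.
\end{corollary}

\noindent\emph{Proof of Theorem \ref{main}.}
We start with the easy case $p\mid e$. Choose a function $v$ with only simple
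poles. By Riemann--Roch, there is $h\in k(C)$ whose polar divisor is reduced
and contains all poles of $v$ and all zeros of $dv$. Put $f=v+h^e$, so that
$df=dv$. Then $f$ has index $e$ at the poles of $h$, and is unramified
elsewhere.

Next let $p=0$. We construct a function with odd indices as in \cite{AP}.
Choose a theta characteristic $\vartheta$ and a point $x$, and put $n=2g+1$.
Then $h^0(\vartheta(nx))=n$, and the exact forms have codimension $2g$ in
$H^0(\Omega^1_C(2nx))$, by Riemann--Roch. So exactness of $s^2$, for
$s\in H^0(\vartheta(nx))$, amounts to $2g$ homogeneous quadratic equations in
$2g+1$ variables. A nonzero solution gives a function $f$ with $df=s^2$. All
its indices are odd, and we conclude by Lemma \ref{tame splitting} (iii) and
Proposition \ref{local to global}.

It remains to prove (ii). The condition is necessary by Proposition
\ref{necessary}. For the converse put $q=q(e)$. We first treat an auxiliary
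index and then pass to $e$.

Suppose $q=1$, so that $p\geq5$. By Proposition \ref{low level} there is a
pseudo-coordinate modulo $p$. Corollary \ref{parity}, applied to the index $3$
with $Q=p$, gives a function with only triple ramification. By Lemma
\ref{tame splitting} (ii), its germs are splittable for the index $e$, and
Proposition \ref{local to global} finishes this case.

Suppose $q\geq3$, and let $f$ be a pseudo-coordinate modulo $q$. Consider the
auxiliary index $e_0=q-1$. We have $q(e_0)=q$, and Proposition
\ref{invariance} applies to $e_0$ with $Q=q$. A germ $f_x=\gamma(u)$ is
$\SL_2(k((z^q)))$-equivalent to $z^{2mq}\det(\gamma)u$ for every $m\in\ZZ$. For
suitable $m$ this has order $1$ or $1-q$, hence index $1$ or $e_0$. So all
germs of $f$ are splittable for $e_0$, and $C$ has a function $f_0$ with only
$(q-1)$-fold ramification.

Now write $\pm e=1+mq$ with $p\nmid m$. As $q\geq3$, this number topologically
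generates the multiplicative group $1+q\ZZ_p$, which contains $1-q$. Fix a
power $Q>e$ of $p$. Then there are $j\geq0$ and $l\in\ZZ$ with
$q-1=\pm e^j+lpQ$, and consequently
$$
u^{q-1}=(u^l)^{pQ}\,u^{\pm e^j}.
$$
If $p$ is odd, this shows that Corollary \ref{parity} applies to $f_0$. If
$p=2$, it shows that $u^{q-1}$ is $\SL_2(k((z^Q)))$-equivalent to a germ of
index $e^j$. Then all germs of $f_0$ are splittable for $e$, and Proposition
\ref{local to global} applies once more.
\qed

\section{Triple ramification in small degrees}

In characteristic zero, one may start from a degenerate limit of coverings of
the generic curve. If we approach $C$ from a general direction, and let the
inserted points move, few insertions are needed.

\begin{theorem}\label{degree}
Suppose $p=0$. Let $C$ be a curve of genus $g\geq2$, and let $d>5g$. Then there
is a map $C\ra\PP^1$ of degree $d$ with only triple ramification and at most
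one ramification point in each fiber. Its monodromy group is $A_d$.
\end{theorem}

\proof
Here $e=3$ and $q=1$, so $\shT$ is the tangent sheaf. Put
$b=\lfloor3g/2\rfloor$ and $d_0=d-2b\geq2g+1$. By \cite{BW}, Theorem 10 (a),
which extends \cite{MV}, the generic curve of genus $g$ has a map of degree
$d_0$ with the required ramification. The same then holds on a dense open
subset $M\subset M_g$.

\emph{Step 1: Choice of a direction.}
Let $W$ be the smooth variety of tuples $(y_i,v_i)_{1\leq i\leq b}$, where the
$y_i\in C$ are distinct, $v_i$ is the nonzero principal part of a vector field
with a simple pole at $y_i$, and
$$
H^0\bigl((\Omega^1_C)^{\otimes2}(y_i+y_j-2y_1-\ldots-2y_b)\bigr)=0
\qquad\text{for all } i\neq j.
$$
In characteristic zero, a general double point imposes two conditions on any
space of sections of dimension at least two. As $2b-2\geq3g-3$, it follows that
$W$ is nonempty. Let $\Sigma:W\ra H^1(\shT)$ send a tuple to the class of
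$\sum v_i$. Varying $v_l$ and $y_l$ gives the tangent directions
$z^{-1}\partial_z$ and $z^{-2}\partial_z$ at $y_l$. By Serre duality these span
$H^1(\shT)$, even if the second direction is omitted for $l=i,j$. Hence the
maps
$$
(\Sigma,y_i,y_j):W\longrightarrow H^1(\shT)\times C\times C
$$
are smooth. Fix a nonzero class $\kappa\in\Sigma(W)$ and an irreducible
component $W_\kappa$ of its fiber. Then each projection
$(y_i,y_j):W_\kappa\ra C\times C$ is dominant.

\emph{Step 2: Degeneration.}
In the smooth base of the universal deformation of $C$, choose a formal arc
with tangent vector $\kappa$ whose generic point maps to $M$. After a base
change $t\mapsto t^n$, we obtain a family $X\ra\Spec k[[t]]$ whose generic fiber
has a function $\Phi$ of degree $d_0$ with the required ramification. The
family is trivial modulo $t^n$, and has class $t^n\kappa$ modulo $t^{n+1}$.

The local ring of $X$ at the generic point of $C$ meets the $k((t))$-span of
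$1,\Phi$ in a lattice. The reductions of a basis of this lattice are linearly
independent over $k$. So after changing the coordinate on $\PP^1$, we may
assume that $\Phi$ reduces to a nonconstant function $f$ on $C$. Choose a
finite set $S\subset C$ such that $\Phi$ is regular and $f$ is unramified at
all points of $U=C-S$. All ramification points of $\Phi$ specialize into $S$.
By Step 1 there is a tuple in $W_\kappa$ with $y_i\in U$ such that the values
$f(y_i)$ are distinct, and differ from the specializations of the branch points
of $\Phi$.

Trivialize the formal completions of $X$ along $U$ and at the points of $S$,
extending the trivialization modulo $t^n$. Then $\Phi$ gives a series
$F\in\O(U)[[t]]$ and deformations $G_x$ for $x\in S$. These agree modulo $t^n$.
The obstruction of Lemma \ref{obstruction} to extending this gluing modulo
$t^{n+1}$ is $\pm t^n\kappa$, since $(G_x-F)\partial$ is the difference of the
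two trivializations to this order.

\emph{Step 3: Correction.}
Adjoin the $y_i$ to $S$, with uniformizers $z=f-f(y_i)$, and set
$$
G_{y_i}=f(y_i)+z+\frac{8\epsilon_i(z-\eta_i)}{(z-\eta_i)^2+\epsilon_i},
\qquad \epsilon_i=t^n\alpha_i,
$$
with $\alpha_i\in k[[t]]^\times$ and $\eta_i\in tk[[t]]$. Taking
$\sigma_{y_i}=F-f(y_i)$, we still have a gluing modulo $t^n$. Since
$G_{y_i}\equiv f+8t^n\alpha_i(0)z^{-1}$ modulo $t^{n+1}$, and our tuple lies in
$W_\kappa$, we may choose the $\alpha_i(0)\neq0$ so that the obstruction
vanishes.

Suppose we have a gluing modulo $t^{n+l}$ with $l\geq1$. Adding $a_it^l$ to
$\alpha_i$ and $c_it^l$ to $\eta_i$ changes $G_{y_i}$ by
$$
8t^{n+l}\bigl(a_iz^{-1}+c_i\alpha_i(0)z^{-2}\bigr)\mod t^{n+l+1}.
$$
The corresponding classes span $H^1(\shT)$, so the gluing extends for suitable
$a_i,c_i\in k$. By induction and Lemma \ref{algebraization}, we obtain a
function on $C_K$.

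Its ramification points specializing into the original set $S$ have the same
indices and images as those of $\Phi$. Moreover,
$$
G_{y_i}'=\left(\frac{(z-\eta_i)^2-3\epsilon_i}{(z-\eta_i)^2+\epsilon_i}
\right)^2.
$$
So each $y_i$ contributes two triple points, with images
$f(y_i)+\eta_i\pm3\sqrt{3\epsilon_i}$. By the choice of the $y_i$, all
ramification points have distinct images. The Hurwitz formula gives the degree
$d_0+2b=d$. These properties are constructible, so such a map exists over $k$,
as in Proposition \ref{local to global}. Its monodromy group is transitive and
generated by $3$-cycles, hence equal to $A_d$.
\qed

\begin{thebibliography}{99}

\bibitem{AP} M.~Artebani, G.~P.~Pirola:
Algebraic functions with even monodromy.
Proc.\ Amer.\ Math.\ Soc.\ 133 (2005), 331--341.

\bibitem{Atiyah} M.~Atiyah:
Vector bundles over an elliptic curve.
Proc.\ London Math.\ Soc.\ 7 (1957), 414--452.

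\bibitem{BW} I.~Bouw, S.~Wewers:
Alternating groups as monodromy groups in positive characteristic.
Pacific J.\ Math.\ 222 (2005), 185--200.

\bibitem{FMNP} G.~Farkas, R.~Moschetti, J.~C.~Naranjo, G.~P.~Pirola:
Alternating Catalan numbers and curves with triple ramification.
Ann.\ Sc.\ Norm.\ Super.\ Pisa Cl.\ Sci.\ 22 (2021), 665--690.

\bibitem{FKK} M.~Fried, E.~Klassen, Y.~Kopeliovich:
Realizing alternating groups as monodromy groups of genus one covers.
Proc.\ Amer.\ Math.\ Soc.\ 129 (2001), 111--119.

\bibitem{Fulton} W.~Fulton:
Hurwitz schemes and irreducibility of moduli of algebraic curves.
Ann.\ of Math.\ 90 (1969), 542--575.

\bibitem{GHS} T.~Graber, J.~Harris, J.~Starr:
Families of rationally connected varieties.
J.\ Amer.\ Math.\ Soc.\ 16 (2003), 57--67.

\bibitem{EGA} A.~Grothendieck:
\'El\'ements de g\'eom\'etrie alg\'ebrique III, premi\`ere partie.
Publ.\ Math.\ IH\'ES 11 (1961).

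\bibitem{Hoshi} Y.~Hoshi:
Frobenius-projective structures on curves in positive characteristic.
Publ.\ Res.\ Inst.\ Math.\ Sci.\ 56 (2020), 401--430.

\bibitem{KLW} K.~Kedlaya, D.~Litt, J.~Witaszek:
Tamely ramified morphisms of curves and Belyi's theorem in positive
characteristic. arXiv:2010.01130.

\bibitem{MV} K.~Magaard, H.~V\"olklein:
The monodromy group of a function on a general curve.
Israel J.\ Math.\ 141 (2004), 355--368.

\bibitem{Mochizuki} S.~Mochizuki:
Foundations of $p$-adic Teichm\"uller theory.
AMS/IP Stud.\ Adv.\ Math.\ 11, Amer.\ Math.\ Soc., Providence, 1999.

\bibitem{Schroeer} S.~Schr\"oer:
Curves with only triple ramification.
Ann.\ Inst.\ Fourier 53 (2003), 2225--2242.

\bibitem{SY} Y.~Sugiyama, S.~Yasuda:
Belyi's theorem in characteristic two.
Compos.\ Math.\ 156 (2020), 325--339.

\bibitem{Wak14} Y.~Wakabayashi:
An explicit formula for the generic number of dormant indigenous bundles.
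Publ.\ Res.\ Inst.\ Math.\ Sci.\ 50 (2014), 383--409.

\bibitem{Wak22} Y.~Wakabayashi:
Arithmetic liftings and 2d TQFT for dormant opers of higher level.
arXiv:2209.08528.

\end{thebibliography}

\end{document}
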